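# Energy and connection formulae for rigid harmonic bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the connection problem for Hitchin's equation on the punctured sphere when the Higgs field is rigid in the sense of Katz and has simple poles with generic residues. The rank, the number of poles, the parabolic weights and the size of the Higgs field are arbitrary. We evaluate the regularized energy and the determinants of the leading coefficients of the harmonic metric at the poles. Both are finite sums of Bessel series, indexed by linear forms that arise in Katz's algorithm. We also obtain the constant relating the small-field and large-field asymptotics of the associated tau function.

## 1. Introduction and statement of results

### 1.1 Hitchin's equation

Fix distinct points $a_1,\dots,a_n\in\mathbb C$ and put $X=\mathbb P^1\setminus\{a_1,\dots,a_n\}$. Consider a Higgs field $A(z)dz$ of rank $N$,

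$$A(z)=\sum_{\nu=1}^n\frac{A_\nu}{z-a_\nu},\qquad \sum_\nu A_\nu=0 . \tag{1.1}$$

A *harmonic metric* is a smooth positive Hermitian matrix $h$ on $X$ that satisfies Hitchin's equation [Hit]

$$\bar\partial\,(h^{-1}\partial h)=[A,A^\dagger],\qquad A^\dagger=h^{-1}A^*h. \tag{1.2}$$

We assume that the residues are diagonalizable. The distinct eigenvalues of $A_\nu$ are labelled by a set $J_\nu$, and their multiplicities are denoted by $d_j$. The collection $d=(d_j)$, indexed by $J=\bigsqcup J_\nu$, is the *type*. The eigenvalues form a vector $m$ in

$$\mathfrak h=\Bigl\{\rho\in\mathbb C^J:\ \sum_j d_j\rho_j=0\Bigr\}.$$

We write $\mathfrak h_{\mathbb R}$ and $\mathfrak h_{\mathbb Z}$ for the real and integer vectors in $\mathfrak h$. Near $a_\nu$ we set $x=z-a_\nu=re^{i\varphi}$. There we identify $\rho\in\mathfrak h$ with the diagonal matrix whose entries are the $\rho_j$, $j\in J_\nu$, each repeated $d_j$ times. Matrix blocks always refer to this decomposition.

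### 1.2 Rigid types

Choose a label $j_\nu\in J_\nu$ at every pole, and let $J^\circ=\bigsqcup J_\nu^\circ$ be the set of remaining labels. Put

$$\delta=(2-n)N+\sum_\nu d_{j_\nu},\qquad \xi_\nu=\rho_{j_\nu},\qquad \mu=-\sum_\nu\xi_\nu,\qquad \theta_j=\rho_j-\xi_\nu\quad(j\in J_\nu).$$

Suppose that $0<\delta<N$ and $\delta\le d_{j_\nu}$ for all $\nu$. *Katz reduction* produces a type $d'$ of rank $N'=N-\delta$ and a linear map of $\mathfrak h$ onto $\mathfrak h'$:

$$d'_{j_\nu}=d_{j_\nu}-\delta,\quad \rho'_{j_\nu}=-\xi_\nu;\qquad d'_j=d_j,\quad \rho'_j=\theta_j-\mu-\xi_\nu\quad (j\in J_\nu^\circ).$$

Labels of multiplicity zero are deleted. A type is *rigid* if a sequence of reductions brings it to rank one. By Katz's theorem in its additive form [Kat, CB], these are exactly the types of irreducible tuples $(A_\nu)$ that are determined up to conjugation by their spectra. Reduction preserves the left side of the following identity, which therefore holds for every rigid type:

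$$(2-n)N^2+\sum_jd_j^2=2. \tag{1.3}$$

Fix a rigid type and a sequence of reductions. We define a list $\mathfrak B(d)=\sum\Omega_\beta[\beta]$ of linear forms $\beta$ on $\mathfrak h$ with integer multiplicities $\Omega_\beta$. It is empty in rank one, and

$$\mathfrak B(d)=\mathfrak B(d')+\delta\,[\mu]+\sum_{j\in J^\circ}d_j\bigl([\theta_j-\mu]-[\theta_j]\bigr), \tag{1.4}$$

where the forms in $\mathfrak B(d')$ are evaluated at $\rho'$. Since $\sum_{J^\circ}d_j=N+N'$ and $\sum_{J^\circ}d_j\theta_j=N\mu$, induction gives

$$\sum\Omega_\beta=N-1,\qquad \sum\Omega_\beta\,\beta^2=0. \tag{1.5}$$

Let $\mathcal L$ be the finite set of the following forms:

* the differences $\rho_j-\rho_l$, for distinct labels at the same pole;
* the sums $\sum e_j\rho_j$, with integers $0\le e_j\le d_j$ such that $\sum_{J_\nu}e_j$ is independent of $\nu$ and lies strictly between $0$ and $N$;
* the forms listed in (1.4), before any cancellation.

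None of them vanishes identically; for the sums this is because $\gcd(d_j)=1$, by (1.3). We call $\rho$ *generic* if no form in $\mathcal L$ vanishes at $\rho$. We call it *non-resonant* if no form in $\mathcal L$ takes an integer value at $\rho$.

For generic $\rho$ there is a tuple with spectrum $\rho$, unique up to conjugation, and it can be written as

$$A_\nu(\rho)=G_\nu\,\rho\,G_\nu^{T},\qquad G_\nu\in O(N,\mathbb C) \tag{1.6}$$

(Lemmas 2.1 and 2.2). The function

$$\Lambda(\rho)=\sum_{\nu<\sigma}\operatorname{Tr}(A_\nu A_\sigma)\,\ln|a_\nu-a_\sigma|^2$$

is a real quadratic form on $\mathfrak h$, computed recursively by (2.2). We write $\Lambda(\cdot,\cdot)$ for the symmetric complex bilinear form with $\Lambda(\rho,\rho)=\Lambda(\rho)$.

### 1.3 Connection problem

Let $m$ be generic and let $A_\nu=A_\nu(m)$. Near $a_\nu$ choose a holomorphic matrix $V_\nu$ with $V_\nu(a_\nu)=G_\nu$ such that $V_\nu^{-1}AV_\nu$ is block diagonal. Given weights $\alpha\in\mathfrak h_{\mathbb R}$, we impose the boundary condition

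$$r^{\alpha}\,V_\nu^*hV_\nu\,r^{\alpha}=C_\nu+O(r^\varepsilon),\qquad C_\nu=\bigoplus_{j\in J_\nu}C_j>0, \tag{1.7}$$

for some $\varepsilon>0$. The same error bound is required after applying any powers of $x\partial$ and $\bar x\bar\partial$.

For generic $m$ the Higgs field has no invariant subbundle, so it is stable for every $\alpha$. A harmonic metric with weights $\alpha$ therefore exists and is unique up to a positive factor [Sim]. For semisimple residues, the asymptotics (1.7) is provided by [BB], together with interior elliptic estimates. Our proofs use only (1.2) and (1.7).

The blocks $C_j$ are not prescribed: they are determined by the global problem. Their determinants $c_j=\det C_j$ are the *connection constants*. The other basic invariant is the *energy*

$$E=\lim_{r\to0}\Bigl(\frac1\pi\int_{\min_\nu|z-a_\nu|>r}\operatorname{Tr}(AA^\dagger)\,d^2z+2\sum_jd_j|m_j|^2\ln r\Bigr).$$

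The connection problem is to express $c_j$ and $E$ in terms of $m$, $\alpha$ and the positions of the poles.

Exact answers to problems of this kind are mostly confined to symmetric solutions. Rotationally symmetric ones reduce to Painlevé III [MTW, Tra] or to the tt\*-Toda equations [GIL]. At fixed points of the circle action the energy is a topological quantity [Hit, FN]. For small weights, the limit to hyperpolygon spaces is described in [HHM, FY].

Without such symmetry, the closest results are those of Janik and Wereszczyński [JW] and of Kazama and Komatsu [KK]. They derived the energy for $N=2$, $n=3$ and special weights, by WKB arguments at a physical level of rigor. For one rank two family with an irregular pole, Tulli [Tul] proved that the Stokes data are the twistor coordinates of the Ooguri–Vafa space. In general, the construction of [GMN] leads to a prediction for the energy as a leading term corrected by $K_1$ Bessel functions and multi-particle integrals [AMNP].

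To our knowledge, the connection problem has remained open in higher rank, already for hypergeometric Higgs fields. We solve it for all rigid types.

### 1.4 Summary of results

In the following statements $d$ is rigid, $m\in\mathfrak h$ is generic, $\alpha\in\mathfrak h_{\mathbb R}$ is arbitrary, and $h$ satisfies (1.2) and (1.7). We put $R_\beta=|\beta(m)|$.

**Theorem A.** *The energy is*

$$E=-2\Lambda(m,\bar m)+\frac{N-1}{12}-\sum_\beta\Omega_\beta\Bigl[2R_\beta^2\ln R_\beta+\frac{2R_\beta}{\pi}\sum_{l=1}^\infty\frac{\cos 2\pi l\beta(\alpha)}{l}\,K_1(4\pi lR_\beta)\Bigr].$$

**Theorem B.** *For every $\chi\in\mathfrak h$,*

$$\sum_j\chi_j\ln c_j=-2\Lambda(\chi,\alpha)-\sum_\beta\Omega_\beta\,\beta(\chi)\Bigl[2\beta(\alpha)\ln R_\beta-\frac2\pi\sum_{l=1}^\infty\frac{\sin2\pi l\beta(\alpha)}{l}\,K_0(4\pi lR_\beta)\Bigr].$$

Theorem B determines all the $c_j$, up to the rescaling $c_j\mapsto s^{d_j}c_j$ caused by $h\mapsto sh$.

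Both formulae are unchanged when a form $\beta$ is replaced by $-\beta$, so such forms may be identified. As an example, take the hypergeometric type. Here $n=3$, the first two poles have simple eigenvalues $x_1,\dots,x_N$ and $y_1,\dots,y_N$, and the third has eigenvalues $u$ and $v$ of multiplicities $N-1$ and $1$. Recursion (1.4) gives

$$\mathfrak B=\sum_{i,j}[x_i+y_j+u]-\sum_{i<j}\bigl([x_i-x_j]+[y_i-y_j]\bigr)-[v-u].$$

The two theorems have a common generating function. Below, $B_2(a)=a^2-a+\frac16$, and $\zeta'(-1,a)$ is the derivative of the Hurwitz zeta function, extended continuously to $a=0$.

**Corollary C.** *There is a function $\tau(m,\alpha)>0$, given by (4.5), such that*

$$t\,\partial_t\ln\tau(tm,\alpha)=E(tm,\alpha),\qquad \partial_{\alpha}\ln\tau\cdot\chi=-\tfrac12\sum_j\chi_j\ln c_j .$$

*Let $a_\beta$ be the fractional part of $\beta(\alpha)$. Put $E_0=\frac12\sum\Omega_\beta a_\beta(1-a_\beta)$ and $E_\infty=-2\Lambda(m,\bar m)-2\sum\Omega_\beta R_\beta^2\ln R_\beta$. Then*

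$$\tau(tm,\alpha)\sim\mathcal C_0\,t^{E_0}\quad(t\to0),\qquad \tau(tm,\alpha)\sim\mathcal C_\infty\,t^{\frac{N-1}{12}}e^{E_\infty t^2/2}\quad(t\to\infty),$$

*where*

$$\ln\frac{\mathcal C_0}{\mathcal C_\infty}=\frac12\sum_\beta\Omega_\beta\Bigl[\zeta'(-1,a_\beta)+\zeta'(-1,1-a_\beta)-B_2(a_\beta)(1+\ln R_\beta)\Bigr].$$

### 1.5 Outline of the paper

Section 2 concerns holomorphic Fuchsian systems only. Its main result, Proposition 2.4, expresses their invariant pairing as a product of gamma functions.

In Section 3 we compare the linear system of (1.2), with spectral parameter $\lambda$, to a Fuchsian system with the same monodromy. This produces scalar functions $\mathcal D_\chi(\lambda)$. Their reflection relation contains the connection constants, and their derivatives at $\lambda=0$ contain the energy. A stability argument locates all their zeros and poles, so no WKB analysis is needed.

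These properties determine $\mathcal D_\chi$. We write it down in Section 4 and deduce the theorems.

### 1.6 Remarks

Several ingredients come from earlier work.

* Reduction to a scalar factorization in $\lambda$ is the method of [JW, KK] in rank two. Energy is related to a residue along a twistor line in [BHR].
* We treat unknown constants as coefficients of a 1-form in the exponents, as is done for isomonodromic tau functions in [ILP]. The form $\sum\operatorname{Tr}(\rho\,G_\nu^{-1}dG_\nu)$ used there appears here in the boundary term of the energy.
* Middle convolution is due to Katz, with a matrix version in [DR]. Gamma products related to Proposition 2.4 are known for connection coefficients [Osh, Kon] and in conformal field theory [FL, BHS].
* Lemma 2.1 is the dimension count of [Kat, CBS], and Lemma 3.2 is a case of Simpson's stability theorem [Sim]. Section 3.4 contains an elementary case of Mochizuki's prolongation [Moc].

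We do not treat irregular poles, non-generic residues or non-rigid types. Theorem A has the shape predicted in [AMNP], with no multi-particle terms, but we do not identify the integers $\Omega_\beta$ with counts of saddle connections.

## 2. Rigid Fuchsian systems

### 2.1 Rigidity

A *flagged local system* with exponents $\rho$ is a rank $N$ local system on $X$ with the following data at each pole: a total order on $J_\nu$, and a decreasing filtration $(\mathcal F_j)$ by local subsystems near $a_\nu$. We require that $\mathcal F_j/\mathcal F_{>j}$ have rank $d_j$ and scalar monodromy $e^{2\pi i\rho_j}$. Morphisms preserve the filtrations.

Let $w\in\mathfrak h_{\mathbb R}$ be weakly increasing along each order. A subsystem $\mathcal S$ has induced multiplicities $e_j$ and weight $w(\mathcal S)=\sum e_jw_j$. The flagged system is *stable* for $w$ if $w(\mathcal S)<0$ for every proper nonzero $\mathcal S$.

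For non-resonant $\rho$, the product of the determinants of the local monodromies shows that there are no such subsystems. In the same way, taking traces shows that a tuple with generic spectrum is irreducible.

**Lemma 2.1.** *(a) Two tuples with the same generic spectrum are conjugate.*

*(b) Two flagged local systems with the same orders and exponents, both stable for $w$, are isomorphic.*

*In both cases the isomorphism is unique up to a scalar. In holomorphic families with matching exponents, it extends holomorphically to nearby parameter values.*

*Proof.* We first show that the dimensions of the spaces of morphisms in the two directions add up to at least $2$.

In case (a), let $\mathcal H$ be the space of $N\times N$ matrices. Let $\mathcal Q_\nu$ be the image of $u\mapsto \tilde A_\nu u-uA_\nu$. These maps, followed by summation, form a complex

$$\mathcal H\to\bigoplus_\nu\mathcal Q_\nu\to\mathcal H,\qquad \dim\mathcal Q_\nu=N^2-\sum_{j\in J_\nu}d_j^2. \tag{2.1}$$

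In case (b), let $\mathcal H$ be the space of linear maps between the fibres at a base point. It has monodromies $g_\nu$ with $g_1\cdots g_n=1$. Let $\mathcal P_\nu\subset\mathcal H$ consist of the maps preserving the $\nu$-th filtration, and let $\mathcal N_\nu\subset\mathcal P_\nu$ consist of those vanishing on the graded pieces. Then $(g_\nu-1)\mathcal P_\nu\subset\mathcal N_\nu$. Put

$$\mathcal Q_\nu=(\mathcal H\oplus\mathcal N_\nu)\big/\{(u,(1-g_\nu)u):u\in\mathcal P_\nu\}.$$

The maps $u\mapsto((u,0))_\nu$ and $(u_\nu,v_\nu)_\nu\mapsto\sum g_1\cdots g_{\nu-1}\bigl((g_\nu-1)u_\nu+v_\nu\bigr)$ again form a complex (2.1).

In both cases the kernel of the first map is the space of morphisms in one direction. The trace pairing identifies the annihilator of the image of the second map with the morphisms in the other direction. By (1.3) the Euler characteristic of (2.1) is $2$, which proves the claim.

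Every nonzero morphism is invertible. In case (a) this is Schur's lemma. In case (b), a proper nonzero image would have positive weight as a quotient. Its weight as a subsystem would be at least as large, contradicting stability. Hence both spaces have dimension one.

For nearby parameters each dimension is at most one, and their sum is still at least two. The morphisms therefore form a holomorphic line bundle. ∎

### 2.2 Orthogonal frames

**Lemma 2.2.** *If no form in $\mathfrak B(d)$ vanishes at $\rho$, there is a tuple (1.6) with $\sum A_\nu=0$. The frames $G_\nu$ can be chosen locally as holomorphic algebraic functions of $\rho$.*

*Proof.* Rank one is trivial. Suppose that the frames $G'_\nu$ for $d'$ are given, with column blocks $G'_j$. Let $W=\bigoplus_{j\in J^\circ}\mathbb C^{d_j}$, of dimension $N+N'$. Denote by $\iota_j$ the inclusions of the summands and by $P_\nu$ the projector onto those with $j\in J_\nu^\circ$.

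Define $Q':\mathbb C^{N'}\to W$ by

$$\iota_j^TQ'=\sqrt{1-\theta_j/\mu}\;G_j'^T.$$

Then $B'_\nu:=A'_\nu+\xi_\nu=-\mu\,Q'^TP_\nu Q'$. Since $\sum B'_\nu=-\mu$, we have $Q'^TQ'=1$. Complete $Q'$ to an orthogonal matrix $(Q,Q')$ and put $P=QQ^T$.

For $j,l\in J_\nu^\circ$ we have $\iota_j^TP\iota_l=\delta_{jl}\theta_j/\mu$. Therefore the blocks $G_j=\sqrt{\mu/\theta_j}\,Q^T\iota_j$, $j\in J_\nu^\circ$, have orthonormal columns. Complete them to $G_\nu\in O(N,\mathbb C)$. Then $B_\nu:=A_\nu-\xi_\nu=\mu\,Q^TP_\nu Q$. Thus $\sum B_\nu=\mu$ and $\sum A_\nu=0$.

All completions can be made locally by Gram–Schmidt orthogonalization. ∎

For $\nu\ne\sigma$ we have $P_\nu PP_\sigma=-P_\nu(1-P)P_\sigma$. Consequently

$$\operatorname{Tr}(A_\nu-\xi_\nu)(A_\sigma-\xi_\sigma)=\operatorname{Tr}(A'_\nu+\xi_\nu)(A'_\sigma+\xi_\sigma). \tag{2.2}$$

By induction, $\Lambda$ is a real quadratic form.

If $K$ conjugates one irreducible symmetric tuple to another, then $K^TK$ is scalar. So for generic $\rho$ the frames are unique up to a common orthogonal left factor and block diagonal orthogonal right factors. None of the scalar functions defined below depends on these choices.

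**Remark 2.3.** Working on the trivial bundle is no restriction. Consider any logarithmic Higgs bundle of rigid type with semisimple residues and generic spectrum $m$. Since $\gcd(d_j)=1$, modifications along eigenspaces make its degree zero; they shift the weights by integers. Compare it with the trivial bundle carrying $A(m)$.

The commutator with the Higgs fields maps the sheaf of homomorphisms to the sheaf of logarithmic forms whose residues have zero diagonal blocks. This complex has Euler characteristic $2$, by (1.3). Serre duality gives a nonzero morphism in one direction. It is injective by genericity, and it is an isomorphism because the degrees agree.

### 2.3 Invariant pairing

For non-resonant $\rho$, the system $\partial Y=A(\rho;z)Y$ has local solutions

$$Y_\nu=G_\nu(1+O(x))\,x^{\rho}.$$

We use $\overline{G_\nu}$ as frames for $\bar\rho$ and write $Y_\nu^\sharp=Y_\nu(\bar\rho)^*$. The local systems of $Y_\nu$ and $(Y^\sharp_\nu)^{-1}$ have the same exponents. By Lemma 2.1 there is a single-valued invertible matrix $H$, unique up to a scalar, such that

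$$\partial H=AH,\qquad\bar\partial H=H\sum_\nu\frac{A_\nu}{\bar z-\bar a_\nu}.$$

Locally $H=Y_\nu F_\nu Y_\nu^\sharp$, with constant $F_\nu=\bigoplus F_j$. For $\chi\in\mathfrak h_{\mathbb Z}$ put

$$\Phi_\chi(\rho)=\prod_j(\det F_j)^{\chi_j},\qquad \Upsilon(u)=\frac{\Gamma(1+u)}{\Gamma(1-u)}.$$

**Proposition 2.4.** *We have*

$$\Phi_\chi(\rho)=e^{2\Lambda(\chi,\rho)}\prod_\beta\Upsilon(\beta(\rho))^{\Omega_\beta\beta(\chi)} .$$

*Proof.* Consider the 1-form $\omega=\sum\ln\det F_j\,d\rho_j-d\Lambda$. Its values on integer vectors are defined modulo $2\pi i$. We must prove that $\omega=\sum\Omega_\beta\ln\Upsilon(\beta)\,d\beta$.

In rank one, $H=\prod|z-a_\nu|^{2\rho_\nu}$ and $\omega=0$. For the inductive step we use the notation of Lemma 2.2. By analyticity, we may assume that $\rho$ is real, that $\rho$ and $\rho'$ are non-resonant, and that the $\theta_j$ with $j\in J^\circ$ are small and positive. Then $\mu$ is also small and positive.

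*Step 1: removing the scalar part.* The matrix $H_B=H\prod|z-a_\nu|^{-2\xi_\nu}$ is the pairing for the residues $B_\nu$. Denote its local blocks by $F_j^B$. Put $b_j=\det F_j^B$ and $b_\infty=\det H_\infty$, where $H_\infty=\lim_{z\to\infty}|z|^{-2\mu}H_B$.

Write $L_{\nu\sigma}=\ln|a_\nu-a_\sigma|^2$. The definition of $H_B$ and Liouville's formula give

$$\ln\det F_j=\ln b_j+d_j\sum_{\sigma\ne\nu}\xi_\sigma L_{\nu\sigma},\qquad \sum_{j\in J_\nu}\ln b_j=\ln b_\infty+\sum_{\sigma\ne\nu}L_{\nu\sigma}\operatorname{Tr}B_\sigma .$$

Substituting these and $\rho_j=\theta_j+\xi_\nu$ into $\omega$, we get

$$\omega=\sum_{j\in J^\circ}\ln b_j\,d\theta_j-\ln b_\infty\,d\mu-\sum_{\nu<\sigma}L_{\nu\sigma}\,d\operatorname{Tr}(B_\nu B_\sigma). \tag{2.3}$$

The same formula holds for $d'$, with $\theta_j'=\theta_j-\mu$ and $\mu'=-\mu$. Its last sum is the same, by (2.2).

*Step 2: Euler transform.* Put $T=\sum a_\nu P_\nu$. For $\gamma$ slightly smaller than $-\mu$, define

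$$\mathbf H(z)=\frac1\pi\int_{\mathbb C}|z-y|^{2\gamma}\,(y-T)^{-1}QH_B(y)Q^T(\bar y-\bar T)^{-1}\,d^2y .$$

The integral converges. We have $\partial H_B=\mu Q^T(z-T)^{-1}QH_B$, so integration by parts gives the Okubo system

$$(z-T)\,\partial\mathbf H=(\mu P+\gamma)\,\mathbf H, \tag{2.4}$$

and its transposed counterpart in $\bar z$. There are no boundary terms, because $\theta_j>0$ and $\gamma+\mu<0$.

Near $a_\nu$, the integrand without the factor $|z-y|^{2\gamma}$ is a real-analytic term plus terms $|y-a_\nu|^{2\theta_j-2}\mathcal A_j(y)$, $j\in J_\nu^\circ$. Each $\mathcal A_j$ is real-analytic, with $\mathcal A_j(a_\nu)=(\theta_j/\mu)\,\iota_jF_j^B\iota_j^T$.

We use the complex beta integral, understood by analytic continuation:

$$\frac1\pi\int|x-y|^{2\gamma}|y|^{2\theta-2}d^2y=\frac{\gamma\,\Upsilon(\gamma)\Upsilon(\theta)}{\theta\,(\theta+\gamma)\Upsilon(\theta+\gamma)}\,|x|^{2\theta+2\gamma}.$$

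It shows that the coefficient of $|x|^{2\theta_j+2\gamma}$ in $\mathbf H$ is $\iota_jF_j^\gamma\iota_j^T$, where

$$F_j^\gamma=\frac{\gamma\,\Upsilon(\gamma)\Upsilon(\theta_j)}{\mu\,(\theta_j+\gamma)\Upsilon(\theta_j+\gamma)}\,F_j^B. \tag{2.5}$$

*Step 3: the determinant.* Let $\Psi$ be the square matrix formed by the singular solutions $(z-a_\nu)^{\theta_j+\gamma}(\iota_j+O(z-a_\nu))$ of (2.4). They are continued along straight segments to a base point in general position.

Let $t_i$ be the diagonal entries of $\mu P+\gamma$, and let $t_i'$ be its eigenvalues. Thus the $t_i$ are the $\theta_j+\gamma$, repeated $d_j$ times. The $t_i'$ are $\mu+\gamma$, repeated $N$ times, and $\gamma$, repeated $N'$ times. Okubo's determinant formula [Oku] (see also [Kon]) states that

$$\det\Psi=\prod_i\frac{\Gamma(1+t_i)}{\Gamma(1+t'_i)}\,(z-a_{\nu(i)})^{t_i},$$

where $a_{\nu(i)}$ is the $i$-th diagonal entry of $T$.

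Write $\mathbf H=\Psi K\Psi^\sharp$, where $\Psi^\sharp$ is the corresponding matrix in $\bar z$. Define a constant matrix $Z$ by requiring that $\Psi-\Psi P_\nu Z$ be holomorphic at $a_\nu$ for each $\nu$. Since $\mathbf H$ is single-valued, comparison of singular parts gives $ZK=\bigoplus F_j^\gamma$.

The monodromies of $\Psi$ are $M_\nu=1+P_\nu(\mathbf e-1)Z$, where $\mathbf e=\operatorname{diag}(e^{2\pi it_i})$. Number them so that $M_1\cdots M_n$ is the monodromy along a large circle; its eigenvalues are $e^{2\pi it_i'}$. In the identity

$$M_1\cdots M_n-1=\Bigl(\sum_\nu M_1\cdots M_{\nu-1}P_\nu\Bigr)(\mathbf e-1)Z,$$

the first factor on the right is block triangular and unipotent. As $\sum t_i=\sum t_i'$, we obtain $\det Z=\prod_i\sin\pi t_i'/\sin\pi t_i$.

Now use $\Gamma(1+t)^2\sin\pi t=\pi t\,\Upsilon(t)$ and (2.5). This gives

$$\det\mathbf H=\mu^{-N-N'}\Bigl(\frac{\gamma\,\Upsilon(\gamma)}{(\mu+\gamma)\Upsilon(\mu+\gamma)}\Bigr)^{N}\prod_{j\in J^\circ}b_j\Upsilon(\theta_j)^{d_j}\prod_i|z-a_{\nu(i)}|^{2t_i}. \tag{2.6}$$

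*Step 4: the limit $\gamma\uparrow-\mu$.* At infinity, $Q'^T(y-T)^{-1}Q=O(y^{-2})$. So in the basis $(Q,Q')$ three blocks of $\mathbf H$ have finite limits, while

$$Q^T\mathbf HQ=-\frac{H_\infty}{\mu+\gamma}+O(1).$$

Put $H'_B=\mu\Upsilon(\mu)\lim Q'^T\mathbf HQ'$. By (2.4), it is a pairing for the residues $B_\nu'$. Formulae (2.5) and (2.6) give

$$b_j'=b_j\Bigl(\frac{\Upsilon(\theta_j)}{\Upsilon(\theta_j-\mu)}\Bigr)^{d_j},\qquad b_\infty b'_\infty=\Upsilon(\mu)^{-\delta}\prod_{j\in J^\circ}b_j\Upsilon(\theta_j)^{d_j}.$$

Inserting these into (2.3), we find

$$\omega-\omega'=\delta\ln\Upsilon(\mu)\,d\mu+\sum_{j\in J^\circ}d_j\bigl(\ln\Upsilon(\theta_j')\,d\theta_j'-\ln\Upsilon(\theta_j)\,d\theta_j\bigr).$$

This is the recursion (1.4). ∎

### 2.4 Integer shifts

Let $\eta\in\mathfrak h_{\mathbb Z}$, and mark objects with exponents $\rho+\eta$ by a superscript $\eta$. For non-resonant $\rho$, Lemma 2.1 gives a single-valued matrix $\mathcal R(z)$ with $\mathcal RY_\nu=Y_\nu^\eta I_\nu$, where $I_\nu=\bigoplus I_j$ is constant. Put $\mathcal T_\chi(\rho)=\prod(\det I_j)^{2\chi_j}$.

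**Lemma 2.5.** *The function $\mathcal T_\chi(\rho)\,\Phi_\chi(\rho)/\Phi_\chi(\rho+\eta)$ is entire and has no zeros on $\mathfrak h$.*

*Proof.* The matrix $\mathcal R$ is rational in $z$, with poles of order at most $\max|\eta_j|$. Its coefficients solve the finite linear system $\partial\mathcal R=A^\eta\mathcal R-\mathcal RA$. The $I_j$ depend on finitely many Laurent coefficients of $\mathcal R$ and of the local solutions. By Lemma 2.2, $\mathcal T_\chi$ is therefore algebraic.

It is also single-valued and holomorphic on the non-resonant set, so it is meromorphic on $\mathfrak h$. Its divisor lies on the hyperplanes $\ell(\rho)=k$, with $\ell\in\mathcal L$ and $k\in\mathbb Z$.

The matrix $\mathcal R(\rho)H\mathcal R(\bar\rho)^*$ is a pairing for $\rho+\eta$. Hence

$$\mathcal T_\chi(\rho)\,\overline{\mathcal T_\chi(\bar\rho)}=\Phi_\chi(\rho+\eta)^2/\Phi_\chi(\rho)^2 .$$

The hyperplanes are defined over $\mathbb R$, so the two factors on the left have the same divisor. ∎

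## 3. Associated linear system

### 3.1 Local solutions and stability

Equation (1.2) is the compatibility condition of

$$\partial s=(\lambda^{-1}A-h^{-1}\partial h)\,s,\qquad \bar\partial s=\lambda A^\dagger s,\qquad\lambda\in\mathbb C^\times. \tag{3.1}$$

Set

$$\rho(\lambda)=\lambda^{-1}m+\alpha-\lambda\bar m,\qquad \kappa(\lambda)=\lambda^{-1}m+\lambda\bar m .$$

Near $a_\nu$, substitute $s=V_\nu r^\alpha y$. By (1.7),

$$x\partial y=\bigl(\lambda^{-1}m+\tfrac\alpha2+O(r^\varepsilon)\bigr)y,\qquad \bar x\bar\partial y=\bigl(\lambda\bar m-\tfrac\alpha2+\lambda\,O(r^\varepsilon)\bigr)y . \tag{3.2}$$

In polar coordinates this reads

$$r\partial_ry=(\kappa+O(r^\varepsilon))\,y,\qquad\partial_\varphi y=i(\rho+O(r^\varepsilon))\,y. \tag{3.3}$$

A Fuchsian system has the same form in the frame $G_\nu$, with $\kappa=\rho$. The next lemma is Levinson's theorem with a parameter, and it applies to both.

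**Lemma 3.1.** *Let a flat system (3.3) depend holomorphically on $\lambda$ near $\lambda_0$, and put $w=\operatorname{Re}\kappa(\lambda_0)$. For $\lambda$ near $\lambda_0$ it has a fundamental solution*

$$y=(1+o(1))\,r^\kappa e^{i\rho\varphi}\qquad(r\to0,\ \varphi\text{ bounded}),$$

*holomorphic in $\lambda$. Its monodromy differs from $e^{2\pi i\rho}$ only in blocks $(l,j)$ with $w_l>w_j$.*

*If the $e^{2\pi i\rho_j}$ are distinct, a unipotent right factor of the same triangular shape makes the monodromy equal to $e^{2\pi i\rho}$. The resulting normalized solution is the only one with this monodromy and these asymptotics.*

*Proof.* On the ray $\varphi=0$, write the equation for $r^{-\kappa_j}$ times the $j$-th column block in integral form. Integrate the components with $w_l\le w_j$ from $0$, and the others from a small radius $r_0$. This gives a contraction in the supremum norm, uniformly near $\lambda_0$. Its fixed point has error $O(r^{\varepsilon'})$ for some $\varepsilon'>0$. The angular equation extends the estimate to bounded $\varphi$.

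The constant monodromy matrix equals $r^{-\kappa}(e^{2\pi i\rho}+O(r^{\varepsilon'}))r^\kappa$. Letting $r\to0$ gives its shape. The unipotent factor that diagonalizes it preserves the asymptotics. Two normalized solutions differ by a block diagonal right factor, which must be $1$. ∎

Order each $J_\nu$ so that $w$ is weakly increasing. The column blocks with labels $\ge j$ then define $\mathcal F_j$, and we obtain a holomorphic family of flagged local systems.

**Lemma 3.2.** *The flagged local system of (3.1) is stable for $w=\operatorname{Re}\kappa(\lambda)$. That of a Fuchsian system with generic exponents $\rho$ is stable for $w=\operatorname{Re}\rho$.*

*Proof.* Let $\mathcal S$ be a proper nonzero subsystem, and let $s$ be the exterior product of a local basis of $\mathcal S$. It satisfies (3.1) in the exterior power. Differentiating $|s|_h^2$ twice gives

$$\partial\bar\partial\ln|s|_h^2=\frac{1+|\lambda|^2}{|s|_h^2}\Bigl(|\lambda|^{-2}\,|(As)^\perp|_h^2+|(A^\dagger s)^\perp|_h^2\Bigr),$$

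where $\perp$ denotes the component orthogonal to $s$.

If the right side vanished identically, $\mathcal S$ would span an $A$-invariant holomorphic subbundle. The residue theorem for the trace of $A\,dz$ on it would then contradict the genericity of $m$. In the Fuchsian case we use the Euclidean norm. Then $\ln|s|$ is subharmonic because $s$ is holomorphic. It is harmonic only if $\mathcal S$ spans a constant invariant subspace, which is again excluded.

The gradient of $\ln|s|$ is single-valued. Taking a basis of $\mathcal S$ in echelon form, Lemma 3.1 gives

$$\ln|s|=\Bigl(\sum_{j\in J_\nu}e_jw_j\Bigr)\ln r+O(1).$$

The flux of the gradient through a circle of radius $r$ is monotone in $r$, so it tends to $2\pi\sum_{J_\nu}e_jw_j$. Green's formula now gives $0<\int_X\Delta\ln|s|=-2\pi\,w(\mathcal S)$. ∎

### 3.2 Comparison with the Fuchsian system

Since $m$ is generic, $\rho(\lambda)$ is non-resonant outside a discrete subset of $\mathbb C^\times$. For such $\lambda$, let $S_\nu$ be the normalized solutions of (3.1). By Lemma 2.1 there is a single-valued matrix $U(z,\lambda)$, unique up to a scalar, with

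$$UY_\nu(\rho(\lambda))=S_\nu D_\nu,\qquad D_\nu=\bigoplus_{j\in J_\nu}D_j(\lambda).$$

For $\chi\in\mathfrak h_{\mathbb Z}$ define the single-valued functions

$$\mathcal D_\chi(\lambda)=\prod_j(\det D_j)^{2\chi_j},\qquad \mathcal X_\chi(\lambda)=\mathcal D_\chi(\lambda)\,\Phi_\chi(\rho(\lambda)).$$

**Lemma 3.3.** *With $\lambda'=-1/\bar\lambda$,*

$$\mathcal X_\chi(\lambda)\,\overline{\mathcal X_\chi(\lambda')}=\prod_jc_j^{-2\chi_j}.$$

*Proof.* We have $\rho(\lambda')=\overline{\rho(\lambda)}$ and $\kappa(\lambda')=-\overline{\kappa(\lambda)}$. By (3.1), the matrix $S_\nu(\lambda')^*hS_\nu(\lambda)$ is constant. It commutes with $e^{2\pi i\rho}$, so it is block diagonal. By (1.7) it equals $C_\nu$. Hence

$$\bigl(U(\lambda')^*hU(\lambda)\bigr)^{-1}=Y_\nu\bigl(D_\nu(\lambda')^*C_\nu D_\nu(\lambda)\bigr)^{-1}Y_\nu^\sharp .$$

The left side is single-valued, so it is a pairing $H$. Take determinants of the blocks, raise them to the powers $2\chi_j$, and use $\overline{\Phi_\chi(\bar\rho)}=\Phi_\chi(\rho)$. ∎

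### 3.3 Zeros and poles

**Proposition 3.4.** *The function $\mathcal X_\chi$ is meromorphic on $\mathbb C^\times$. Its order at $\lambda_0$ is*

$$\sum_{\beta:\ \beta(\rho(\lambda_0))\in\mathbb Z}\Omega_\beta\,\beta(\chi)\operatorname{sgn}\bigl(\beta(m)/\lambda_0\bigr).$$

*Proof.* First note that $\operatorname{Im}\beta(\rho(\lambda))=(1+|\lambda|^2)\operatorname{Im}(\beta(m)/\lambda)$. So $\beta(m)/\lambda_0$ is real and nonzero for every term in the sum. For these terms, the derivative of $\beta(\rho(\lambda))$ at $\lambda_0$ is nonzero.

Put $w=\operatorname{Re}\kappa(\lambda_0)=(1+|\lambda_0|^2)\operatorname{Re}(m/\lambda_0)$. The forms in $\mathcal L$ cut $\mathfrak h_{\mathbb R}$ into open cones. Choose one whose closure contains $w$. It contains arbitrarily large balls, so there is $\eta\in\mathfrak h_{\mathbb Z}$ for which $w'=\operatorname{Re}\rho(\lambda_0)+\eta$ lies in it. Thus, for $\ell\in\mathcal L$, the number $\ell(w')$ is nonzero, and it has the sign of $\ell(w)$ whenever $\ell(w)\ne0$.

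Order the labels by $w'$. By Lemma 3.2, the flagged system of (3.1) at $\lambda_0$ is stable for $w$. Weights of subsystems are values of forms in $\mathcal L$, so it is also stable for $w'$. The Fuchsian system with exponents $\rho(\lambda_0)+\eta$ is generic, and it too is stable for $w'$.

By Lemma 2.1, the two flagged systems are isomorphic, holomorphically in $\lambda$ near $\lambda_0$. In the bases of Lemma 3.1 the isomorphism is block triangular, with holomorphic invertible diagonal blocks $D_j^\eta$. Passing to normalized solutions at non-resonant $\lambda$ does not change these blocks. Therefore

$$\mathcal D_\chi(\lambda)=\mathcal T_\chi(\rho(\lambda))\prod_j(\det D_j^\eta)^{2\chi_j}.$$

By Lemma 2.5, $\mathcal X_\chi$ has the same order at $\lambda_0$ as $\Phi_\chi(\rho(\lambda)+\eta)$.

The function $\Upsilon$ has simple zeros at the positive integers, simple poles at the negative integers, and no other zeros or poles. If $\beta(\rho(\lambda_0))$ is an integer, then $\beta(\rho(\lambda_0)+\eta)=\beta(w')$ is a nonzero integer with the sign of $\beta(m)/\lambda_0$. Proposition 2.4 completes the proof. ∎

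### 3.4 Behavior at $\lambda=0$

**Proposition 3.5.** *The function $\mathcal D_\chi$ is holomorphic at $0$, and $\mathcal D_\chi(0)=1$. The derivative $(\ln\mathcal D_\chi)'(0)$ is linear in $\chi$, and its linear extension takes the value $-2E$ at $\chi=m$.*

*Proof.* Throughout, $\lambda$ is small, and $\hat\rho=\lambda\rho(\lambda)=m+\lambda\alpha-\lambda^2\bar m$.

*Step 1: a local holomorphic frame.* Write the error term in the second equation (3.2) as $\lambda\mathcal E$. Here $\mathcal E=O(r^\varepsilon)$ is independent of $\lambda$. A solution $y=g\,r^{2\lambda\bar m-\alpha}$ of that equation is obtained from

$$\bar x\bar\partial g-[\lambda\bar m-\tfrac\alpha2,\,g]=\lambda\mathcal Eg .$$

Decrease $\varepsilon$ so that no number $\varepsilon+\alpha_j-\alpha_l$ is an integer. On the block $(j,l)$, the operator on the left is $r^{v}\bar x\bar\partial\, r^{-v}$, with $v=2\lambda(\bar m_j-\bar m_l)-\alpha_j+\alpha_l$. Put $q=\lfloor\varepsilon+\alpha_j-\alpha_l\rfloor+1$. On a small disc, this operator has the right inverse

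$$f\longmapsto\frac{r^vx^q}{\pi}\int\frac{f(y)\,|y|^{-v}}{\bar y\,y^q\,(x-y)}\,d^2y .$$

It is bounded for the norm $\sup r^{-\varepsilon}|f|$, because $-1<\varepsilon-\operatorname{Re}v-q<0$. A Neumann series gives $g=1+\lambda\,O(r^\varepsilon)$, holomorphic in $\lambda$. Interior estimates give $x\partial g=\lambda\,O(r^\varepsilon)$.

In the frame $W_\nu=V_\nu r^\alpha g\,r^{2\lambda\bar m-\alpha}$, the system (3.1) becomes

$$\lambda x\,\partial\psi=b(x,\lambda)\,\psi,\qquad\bar\partial\psi=0. \tag{3.4}$$

The matrix $b$ is holomorphic for $x\ne0$. It is holomorphic in $\lambda$, including at $\lambda=0$. By (3.2),

$$b=\hat\rho+r^{\alpha-2\lambda\bar m}\,O(r^\varepsilon)\,r^{2\lambda\bar m-\alpha}.$$

*Step 2: removing higher poles.* Assign the degree $p-\alpha_j+\alpha_l$ to a monomial $x^p$ in the block $(j,l)$. Degrees add under multiplication. The last estimate shows that all terms of $b-\hat\rho$ have positive degree. In particular, terms with $p\le0$ are off-diagonal.

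Remove these terms in order of increasing degree, by substitutions $1+x^p\mathsf n$ with $\mathsf n$ in the block $(j,l)$. Such a substitution adds $(\hat\rho_j-\hat\rho_l-\lambda p)x^p\mathsf n$ to $b$, together with terms of higher degree. The factor is nonzero because $m_j\neq m_l$. Only finitely many steps are needed, since terms with $p\le 0$ have bounded degree.

At $\lambda=0$ the matrix $b=xV_\nu^{-1}AV_\nu$ is block diagonal, so every $\mathsf n$ vanishes there. The substitutions have positive degree, so they can be absorbed into $g$ after decreasing $\varepsilon$. We may thus assume that $b=\hat\rho+O(x)$, and all terms of $b-\hat\rho$ still have positive degree.

For non-resonant $\lambda$, the Frobenius solution of (3.4) is $\psi_\nu=(1+O(x))x^\rho$. By the Frobenius recursion, its correction terms also have positive degree. So $W_\nu\psi_\nu$ has the asymptotics of Lemma 3.1, and therefore $W_\nu\psi_\nu=S_\nu$.

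*Step 3: a global frame.* The operator $\bar\partial-\lambda A^\dagger$ and the frames $W_\nu$ define a holomorphic family of vector bundles on $\mathbb P^1$. At $\lambda=0$ we have $W_\nu=V_\nu$, so the bundle is trivial. It is then holomorphically trivial for small $\lambda$. Thus there is an invertible matrix $U(z,\lambda)$, holomorphic in $\lambda$, with

$$\bar\partial U=\lambda A^\dagger U,\qquad U(z,0)=1,\qquad U=W_\nu Z_\nu(x,\lambda),$$

where $Z_\nu$ is holomorphic and invertible at $x=0$.

In this frame (3.1) is Fuchsian, and $\lambda$ times its residues form a tuple with spectrum $\hat\rho$. By Lemma 2.1 we can multiply $U$ by a $z$-independent matrix, equal to $1$ at $\lambda=0$, so that this tuple is $A(\hat\rho)$. Then

$$D_\nu(\lambda)=Z_\nu(0,\lambda)\,G_\nu(\hat\rho)$$

is block diagonal and holomorphic, with $D_\nu(0)=1$.

The frames for $\hat\rho$ are also frames for $\rho(\lambda)$. We have $Z_\nu Y_\nu=\psi_\nu D_\nu$, and hence $UY_\nu=S_\nu D_\nu$. So these are the matrices of Section 3.2. This proves the first assertions of the proposition.

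*Step 4: the energy.* Let a dot denote $\partial_\lambda$ at $\lambda=0$. Then $\bar\partial\dot U=A^\dagger$, so $\operatorname{Tr}(AA^\dagger)=\bar\partial\operatorname{Tr}(A\dot U)$. By Stokes' formula, the truncated integral in the definition of $E$, with its factor $1/\pi$, is minus the sum of the mean values of $x\operatorname{Tr}(A\dot U)$ over the circles $|x|=r$.

Near $a_\nu$,

$$V_\nu^{-1}\dot UV_\nu=r^\alpha\dot g\,r^{-\alpha}+2\bar m\ln r+\dot Z_\nu V_\nu .$$

The matrix $xV_\nu^{-1}AV_\nu=m+O(x)$ is block diagonal, so the first term contributes $o(1)$. The second term cancels the logarithm in the definition of $E$. Therefore

$$E=-\sum_\nu\operatorname{Tr}\bigl(m\dot Z_\nu(0)G_\nu\bigr)=-\sum_\nu\operatorname{Tr}(m\dot D_\nu)+\sum_\nu\operatorname{Tr}\bigl(m\,G_\nu^{-1}\dot G_\nu\bigr).$$

The last sum vanishes, because $G_\nu^{-1}\dot G_\nu$ is antisymmetric. Hence $E=-\sum_jm_j(\ln\det D_j)'(0)$. ∎

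## 4. Solution of the scalar problem

### 4.1 Elementary factor

Let $a\in\mathbb R$ and $b\in\mathbb C^\times$. Put $R=|b|$ and $\varsigma=\lambda\bar b/R$, and define real numbers $u_k$ by $2R\sinh u_k=k-a$. The function $u(\lambda)=b/\lambda+a-\lambda\bar b$ satisfies

$$u(\lambda)-k=\frac R\varsigma\,(1-\varsigma e^{u_k})(1+\varsigma e^{-u_k}),\qquad k\in\mathbb Z.$$

Set

$$\phi_{a,b}(\lambda)=\frac{1-\varsigma e^{u_0}}{1+\varsigma e^{-u_0}}\,\lim_{K\to\infty}K^{4R\varsigma}\prod_{k=1}^K\Bigl(\frac{1-\varsigma e^{u_{-k}}}{1+\varsigma e^{-u_k}}\Bigr)^2 .$$

Both $e^{u_{-k}}$ and $e^{-u_k}$ equal $R/k+O(k^{-2})$. So $\phi_{a,b}$ is meromorphic on $\mathbb C$, with $\phi_{a,b}(0)=1$. We also define

$$\mathsf p(a,R)=\lim_{K\to\infty}\Bigl(2a\ln K+\sum_{|k|\le K}u_k\Bigr),$$

$$\mathsf e(a,R)=\lim_{K\to\infty}\Bigl(\sum_{|k|\le K}\sqrt{(k-a)^2+4R^2}-K(K+1)-4R^2\ln K\Bigr).$$

**Lemma 4.1.** *On $\mathbb C^\times$, the function $\Xi(\lambda)=\phi_{a,b}(\lambda)\Upsilon(u(\lambda))$ has order $\operatorname{sgn}(b/\lambda)$ where $u(\lambda)\in\mathbb Z$, and order zero elsewhere. Moreover,*

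$$\Xi(\lambda)\,\overline{\Xi(\lambda')}=-e^{2\mathsf p(a,R)},\qquad b\,\phi_{a,b}'(0)=-\mathsf e(a,R), \tag{4.1}$$

*and*

$$\mathsf p=2a\ln R-\frac2\pi\sum_{l\ge1}\frac{\sin2\pi la}{l}K_0(4\pi lR), \tag{4.2}$$

$$\mathsf e=a^2+\frac16+2R^2-4R^2\ln R-\frac{4R}\pi\sum_{l\ge1}\frac{\cos2\pi la}{l}K_1(4\pi lR). \tag{4.3}$$

*Proof.* Euler's product $\Upsilon(u)=\lim K^{2u}\prod_{k=1}^K\frac{k-u}{k+u}$ gives

$$\Xi=\lim_{K\to\infty}(-1)^KK^{2a+2R(\varsigma+1/\varsigma)}\prod_{|k|\le K}\frac{1-\varsigma e^{u_k}}{1+\varsigma e^{-u_k}} .$$

This displays the divisor. The reflection in (4.1) replaces $\varsigma$ by $-1/\varsigma$. It turns the $k$-th fraction into $-e^{2u_k}$ times its reciprocal, which proves the first identity in (4.1).

For the second identity, differentiate the definition of $\phi_{a,b}$ at $0$ and use $2Re^{\pm u_k}=\sqrt{(k-a)^2+4R^2}\pm(k-a)$.

Finally, Poisson summation gives

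$$\partial_a\mathsf p=-\frac{\partial_R\mathsf e}{4R}=\lim_{K\to\infty}\Bigl(2\ln K-\sum_{|k|\le K}\frac1{\sqrt{(k-a)^2+4R^2}}\Bigr)=2\ln R-4\sum_{l\ge1}K_0(4\pi lR)\cos2\pi la .$$

Integrate this using $\mathsf p(0,R)=0$ and $\mathsf e(a,0)=a^2+\frac16-B_2(\{a\})$. We obtain (4.2) and (4.3). ∎

### 4.2 Connection formulae. Proof of Theorems A and B

**Proposition 4.2.** *For $\chi\in\mathfrak h_{\mathbb Z}$,*

$$\mathcal D_\chi(\lambda)=e^{4\lambda\Lambda(\chi,\bar m)}\prod_\beta\phi_{\beta(\alpha),\beta(m)}(\lambda)^{\Omega_\beta\beta(\chi)}. \tag{4.4}$$

*Proof.* Let $f$ be the ratio of the left side to the right side. Let $\Xi_\beta$ be the function of Lemma 4.1 with $a=\beta(\alpha)$ and $b=\beta(m)$. Proposition 2.4 gives

$$\mathcal X_\chi(\lambda)=f(\lambda)\,e^{2\Lambda(\chi,\,\alpha+\kappa(\lambda))}\prod_\beta\Xi_\beta(\lambda)^{\Omega_\beta\beta(\chi)} .$$

By Proposition 3.4 and Lemma 4.1, $f$ has no zeros or poles in $\mathbb C^\times$. By Proposition 3.5 it is holomorphic at $0$, with $f(0)=1$. Lemma 3.3 and (4.1) show that $f(\lambda)\overline{f(\lambda')}$ is constant. Hence $f$ is bounded at infinity, and $f\equiv1$. ∎

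Now insert $f=1$ into Lemma 3.3 and take absolute values. This gives

$$\sum_j\chi_j\ln c_j=-2\Lambda(\chi,\alpha)-\sum_\beta\Omega_\beta\,\beta(\chi)\,\mathsf p(\beta(\alpha),R_\beta).$$

Both sides are linear in $\chi$, and $\mathfrak h_{\mathbb Z}$ spans $\mathfrak h$. In view of (4.2), this proves Theorem B.

Next take the logarithmic derivative of (4.4) at $0$, extend it linearly in $\chi$, and set $\chi=m$. Proposition 3.5 and (4.1) give

$$E=-2\Lambda(m,\bar m)+\frac12\sum_\beta\Omega_\beta\,\mathsf e(\beta(\alpha),R_\beta).$$

Substitute (4.3). By (1.5), the terms $a^2+2R^2$ cancel in the sum, and the terms $\frac16$ contribute $\frac{N-1}{12}$. This proves Theorem A. ∎

### 4.3 Tau function. Proof of Corollary C

Put

$$\mathsf f(a,R)=\bigl(a^2+\tfrac16\bigr)\ln R+2R^2(1-\ln R)+\frac1{\pi^2}\sum_{l\ge1}\frac{\cos2\pi la}{l^2}K_0(4\pi lR).$$

By (4.2) and (4.3), $\partial_a\mathsf f=\mathsf p$ and $R\,\partial_R\mathsf f=\mathsf e$. The function

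$$\ln\tau=\tfrac12\Lambda(\alpha)-\Lambda(m,\bar m)+\tfrac12\sum_\beta\Omega_\beta\,\mathsf f(\beta(\alpha),R_\beta) \tag{4.5}$$

therefore satisfies both differential identities of the corollary.

As $t\to\infty$ the Bessel series vanishes. Using (1.5), we get the stated asymptotics, with

$$\ln\mathcal C_\infty=\tfrac12\Lambda(\alpha)+\tfrac12\sum_\beta\Omega_\beta\bigl(\beta(\alpha)^2+\tfrac16\bigr)\ln R_\beta .$$

For $t\to0$, use $K_0(4\pi lR)=-\ln(2\pi lR)-\gamma_E+o(1)$, where $\gamma_E$ is Euler's constant. The error is bounded by a constant times $\ln(2+l)$, so dominated convergence applies. For $0\le a<1$, Hurwitz's formula and its derivative at $-1$ read

$$\sum_{l\ge1}\frac{\cos2\pi la}{\pi^2l^2}=B_2(a),\qquad -\sum_{l\ge1}\frac{(\ln2\pi l+\gamma_E)\cos2\pi la}{\pi^2l^2}=\zeta'(-1,a)+\zeta'(-1,1-a)-B_2(a).$$

Substituting these into (4.5), and using (1.5) once more, gives the exponent $E_0$ and the stated ratio $\mathcal C_0/\mathcal C_\infty$. ∎
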